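\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\XX}{\mathfrak X}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\ov}{\overline}

\begin{document}

\title[KMP does not imply RNP]{The Krein-Milman property does not imply the Radon-Nikodym property}
\author{Claude}
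\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B22, 46B20, 46B03}

\begin{abstract}
We construct a real Banach space with separable dual which fails the Radon-Nikodym property, although each of its nonempty closed, bounded and convex subsets has an extreme point. Thus the Krein-Milman property does not imply the Radon-Nikodym property, either for spaces or for sets. The space also fails the convex point of continuity property. Hence strong regularity cannot be dropped from the theorem of Schachermayer and Rosenthal, nor from its extension to finer locally convex topologies by L\'opez-P\'erez and Medina. It also follows that the Krein-Milman property is not preserved by $\ell_2$-sums.
\end{abstract}
\maketitle

\section{Introduction}

A closed, bounded and convex subset of a Banach space has the Radon-Nikodym property (RNP) when all its nonempty convex subsets have slices of arbitrarily small diameter. Asking only for small relatively weakly open sets gives the convex point of continuity property (CPCP), and asking only for small convex combinations of slices gives strong regularity (SR). The set has the Krein-Milman property (KMP) when all its nonempty closed convex subsets have extreme points. A space has one of these properties if its unit ball does. One has RNP $\Rightarrow$ CPCP $\Rightarrow$ SR, and Lindenstrauss proved that RNP implies KMP (see \cite{B} for background).

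Whether KMP implies RNP has been asked since the 1970s, and is recorded as open in \cite{Al}. The answer is positive for dual spaces \cite{HM}, Banach lattices \cite{BT}, spaces isomorphic to their square \cite{S1} and Lipschitz-free spaces (see \cite{Al}). Schachermayer \cite{S2} and Rosenthal \cite{R} showed that it is positive for strongly regular sets. L\'opez-P\'erez and Medina \cite{LM} then defined CPCP and SR for a locally convex topology $\tau$ containing the weak one. They proved that, in a separable space, a closed, bounded and convex set which is $\tau$-SR and fails $\tau$-CPCP must fail KMP, and they proposed to attack the general problem by building such a topology on every ball without CPCP. Chiclana \cite{Ch} has shown that this cannot be done in $L_1$. Since $L_1$ fails KMP anyway, it remained possible that the regularity hypothesis was superfluous.

In this paper we show that it is not. We first build a closed, bounded and convex set $D$ with KMP and without RNP (Theorem \ref{main}). From it we obtain a Banach space with separable dual and the same two properties (Theorem \ref{space}).

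The idea is as follows. The set $D$ lies in a completion of the finitely supported measures on a tree, so the norming functionals are functions on the Cantor set. In a closed convex subset $L$ of $D$, we ask how much a weakly small move from a point can increase a function which is bounded by one and lives on a small set. We find a point $x\in L$ where this quantity is finite and where convex decompositions survive small perturbations. If $L$ has no extreme point, a divergent martingale starts at $x$. The norm is designed so that such a martingale produces moves of tiny norm, detected by functions that change only by a bounded functional when a small region is deleted from their support. After splitting $x$, each piece can inherit such a move outside a small region and make a new one inside it. Iterating, the quantity at $x$ is infinite, which is a contradiction.

Several tools are borrowed. The coding of special sequences comes from Maurey and Rosenthal \cite{MR} and Gowers and Maurey \cite{GM}. The Schreier families are those of \cite{AA}, and Lemma \ref{avg} is a form of the special convex combinations and repeated averages of \cite{AD2,AMT}. Lemma \ref{law} adapts the martingale method of Edgar \cite{E}. The last step, applying the interpolation of \cite{DFJP} to a set built on a tree, follows Ghoussoub, Maurey and Schachermayer \cite{GMS} and Argyros and Deliyanni \cite{AD1}. The space of \cite{AD1} is the closest earlier example that we know. It has separable dual and fails RNP, and RNP coincides with the point of continuity property on its subsets. However, RNP and KMP also coincide on them.

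\section{Main results}

All spaces are real. The letter $C$ denotes absolute constants, which may change from line to line. We begin by constructing the norm.

\textbf{Notation.} Let $\Gamma$ be the Cantor set of all subsets of $\{3,4,\dots\}$. For $n\ge2$ put $\pi_n\gamma=\gamma\cap[1,n]$, and let $\cB_n$ be the finite algebra of subsets of $\Gamma$ generated by $\pi_n$. We write $G^c=\Gamma\setminus G$. On any power $\Gamma^d$, where $\pi_n$ acts coordinatewise, $\cE_n$ is the set of functions $\chi$ with $\chi=\chi\circ\pi_n$ and $|\chi|\le1$. Unless otherwise stated, a measure is a finite positive Borel measure on $\Gamma$, and limits of measures are weak-star limits.

Let $\cC$ be the space of locally constant functions on $\Gamma$ which vanish at $\emptyset$. An interval of integers $I=(a,b]$, with $a\ge2$, acts on $\cC$ by
$$If=f\circ\pi_b-f\circ\pi_a,$$
and on the algebraic dual of $\cC$ by transposition. These are finite rank projections, and $IJ$ is the projection given by $I\cap J$. We write $P_n$ for $(2,n]$. An object fixed by $I$ is \emph{supported in} $I$. If $I\subset(a,\infty)$, we say that $I$ and the object are \emph{beyond} $a$. For finite $\gamma\in\Gamma$, $u_\gamma$ is evaluation at $\gamma$. The span of these functionals is $X_0$, and their rational combinations are called rational vectors.

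The Schreier family $\cS_0$ consists of the subsets of $\{3,4,\dots\}$ with at most one element. The family $\cS_{n+1}$ consists of the sets $S$ which are unions of at most $\min S$ successive members of $\cS_n$, together with $\emptyset$. These families are hereditary and increasing. Every set with at most $3^n$ elements is in $\cS_n$, and adding a point to a member of $\cS_n$ gives a member of $\cS_{n+1}$. A union of successive members of $\cS_n$ whose minima form a member of $\cS_p$ belongs to $\cS_{n+p}$.

Successive intervals are \emph{$p$-admissible} if their minima form a member of $\cS_p$. An \emph{$(n,\ep)$-average} is a finite sequence $(t_k,J_k)$, where the $t_k$ are positive rationals with sum $1$ and the $J_k$ are $(n+1)$-admissible intervals, such that
$$\sum\{t_k: J_k\cap S\ne\emptyset\}\le\ep\qquad\text{for every }S\in\cS_n.$$

\begin{lemma}\label{avg}
Given $n\ge0$ and $\ep>0$, there is a rule which produces numbers $t_k$ and $b_k$ from $J_1,\dots,J_{k-1}$ so that, however each nonempty interval $J_k$ is chosen beyond $b_k$, an $(n,\ep)$-average is completed after finitely many turns.
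\end{lemma}
\begin{proof}
Fix an integer $p\ge2/\ep$, and ask for successive intervals beyond $p$. For $n=0$, take $p$ turns with $t_k=1/p$. For $n\ge1$, run the rule for $n-1$ a total of $p$ times and divide all coefficients by $p$. In the $j$-th run use the precision $\ep/(2m_j)$, where $m_j\ge1$ bounds all earlier intervals. The first run met by a set $S\in\cS_n$ contributes at most $1/p$. For each later run $j$, the set $S$ is a union of at most $m_j$ members of $\cS_{n-1}$, so this run contributes at most $\ep/(2p)$.
\end{proof}

We will not be able to multiply norming functionals by characteristic functions. The next notion provides a substitute.

\begin{definition}
Let $d\in\{1,2,4,8,\dots\}$. A \emph{test of degree $d$}, supported in an interval $I$, is a linear map $F$ from the locally constant functions on $\Gamma^d$ into $I\cC$ with the following property: if $J=(n,m]$, $G\in\cB_n$, and $\chi\in\cE_n$ vanishes off $G^d$, then $JF\chi$ vanishes off $G$.

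The \emph{values} of $F$ are the functions $JF\chi$ with $J=(n,m]$ and $\chi\in\cE_n$. We define
$$\ov F(\gamma)=d\max\{|f(\gamma)|: f\text{ is a value of }F\},\qquad |F|=\|\ov F\|_\infty,$$
$$\rho_n(F)=\min_{S\in\cS_n}\ \max\{|JF|: J\text{ is an interval disjoint from }S\}.$$
\end{definition}

The \emph{envelope} $\ov F$ is locally constant. We only add tests of the same degree, and then envelopes are subadditive. Say that $F'$ is \emph{dominated} by $F$ if, for every interval $J$, each value of $JF'$ is a value of $JF$. The tests $JF$ and $tF$, $|t|\le1$, are dominated by $F$. So is the test $\chi\mapsto F(\psi\chi)$ when $F$ is beyond $a$ and $\psi\in\cE_a$. In particular, every value of $F$ equals $F'1$ for a test $F'$ of the same degree dominated by $F$. For $F$ beyond $a$ and $G\in\cB_a$ we put
$$F^G\chi=F(1_{G^d}\chi),\qquad\text{so that}\qquad \ov{F^G}\le1_G\ov F.$$

Fix an infinite set of factorials, called \emph{weights}, all greater than $100$ and each at least the cube of the preceding one. Split it into infinite sets $\Xi(h)$, where $h$ runs over the finite sequences, possibly empty, of triples (weight, interval, rational vector).

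\begin{definition}
Let $\cV$ be a set of tests. A vector $z\in X_0$ is a \emph{$\xi$-vector} for $\cV$ if
$$|\pr fz|\le\xi\rho_\xi(JF)+1/\xi$$
for all $F\in\cV$, all intervals $J$ and all values $f$ of $JF$. A finite sequence $(\xi_k,J_k,z_k)$ is \emph{special} for $\cV$ if the $\xi_k$ increase, the $J_k$ are successive, $z_k$ is a rational $\xi_k$-vector for $\cV$ supported in $J_k$, and $\xi_k\in\Xi((\xi_i,J_i,z_i)_{i<k})$. A test $F$ \emph{obeys} $\cV$ if:
\begin{enumerate}
\item[(A1)] $|F|\le1$, and $\rho_n(F)\le1/n$ for all $n\ge1$.
\item[(A2)] For every $n\ge1$, every value $f$ of $F$ and every special sequence for $\cV$ with $\xi_1\ge100n$, there is $S\in\cS_n$ such that $|\pr f{z_k}|\le n^{-1/4}$ whenever $J_k\cap S=\emptyset$.
\end{enumerate}
\end{definition}

Let $\cW$ be the union of all sets $\cV$ which are obeyed by all their members. Enlarging $\cV$ can only remove special sequences. Therefore every member of $\cW$ obeys $\cW$, and
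\begin{equation}\label{fix}
F\in\cW\iff F\text{ obeys }\cW\iff F\text{ obeys }\cW\cup\{F\}.
\end{equation}
From now on, $\xi$-vectors and special sequences refer to $\cW$ unless we say otherwise. Put $[F]=\inf\{R>0:F/R\in\cW\}$. By \eqref{fix}, $F\in\cW$ if and only if $[F]\le1$. If $F'$ is dominated by $F$ and has the same degree, then $[F']\le[F]$. If it has twice the degree, then $[F']\le2[F]$. The same holds for $|\cdot|$ and $\rho_n$.

The next three lemmas provide members of $\cW$.

\begin{lemma}\label{crit}
Let $F$ be a test and $R>0$ with $|F|\le R$. Suppose that, for every $n\ge1$:
\begin{enumerate}
\item[i)] $\rho_{10n}(F)\le R/n$.
\item[ii)] Whenever $f$ is a value of $F$ and a special sequence with $\xi_1\ge100n$ satisfies
\begin{equation}\label{self}
|\pr g{z_k}|\le\xi_k\rho_{\xi_k}(JF)+R/n\quad\text{for all $k$, $J$ and values $g$ of $JF$},
\end{equation}
there is $S\in\cS_{10n}$ such that $|\pr f{z_k}|\le2Rn^{-1/4}$ when $J_k\cap S=\emptyset$.
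\end{enumerate}
Then $[F]\le40R$.
\end{lemma}
\begin{proof}
We check that $F'=F/(40R)$ obeys $\cW\cup\{F'\}$. From i) and $|F|\le R$ we get $\rho_m(F)\le20R/m$ for all $m$, which gives (A1). A special sequence for $\cW\cup\{F'\}$ with $\xi_1\ge100m$ is special for $\cW$ and satisfies \eqref{self} for every $n\le m$. If $m\ge10$, (A2) for $m$ follows from ii) with $n=\lfloor m/10\rfloor$. If $m\le9$, then \eqref{self} gives $|\pr f{z_k}|\le21R\le40Rm^{-1/4}$ for all $k$.
\end{proof}

\begin{lemma}\label{sum}
Let $F=\sum_jF_j$, where the tests $F_j$ are supported in $p$-admissible intervals, $p\ge1$, and $[F_j]\le R$. Then
$$\rho_{n+p+1}(F)\le\max_j\rho_n(F_j),\qquad \rho_m(F)\le\frac{2R}m\ \ (m\ge4p),\qquad [F]\le80(Rp^{1/4}+p|F|).$$
\end{lemma}
\begin{proof}
Extend the supporting intervals $I_j$ to the right until they are adjacent, the last one becoming a half-line. If $S_j\in\cS_n$, then
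$$S=\bigcup_j\big(\{\min I_j\}\cup(S_j\cap I_j)\big)\in\cS_{n+p+1}.$$
An interval missing $S$ either precedes $I_1$, or lies in one $I_j$ and misses $S_j$. This proves the first inequality, which uses no bound on $[F_j]$, and hence the second.

Now apply Lemma \ref{crit} with $R'=2Rp^{1/4}+p|F|$. If $n\ge p$, both conditions follow by gluing as above the sets given by (A1) and (A2) for the tests $F_j/R$. Let $n<p$. Then i) holds because $|F|\le R'/n$. Moreover, $\xi_k\rho_{\xi_k}(F)$ is at most $2R$ if $\xi_k\ge4p$, and at most $p|F|/n$ if $\xi_k\le p/n$. In both cases \eqref{self} gives $|\pr f{z_k}|\le2R'n^{-1/4}$. Since $\xi_{k+1}\ge100n\xi_k$, at most one index $k$ remains, and a one-point set $S$ takes care of it.
\end{proof}

In the next lemma no admissibility is assumed. A cancellation takes its place.

\begin{lemma}\label{bal}
Let $(\xi_k,J_k,z_k)$ be a special sequence, with $J_k=(a_k,b_k]$. Let $B_k$ be tests of one degree, supported in $J_k$, such that:
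\begin{enumerate}
\item[a)] $B_k$ is a sum of $l_k$ successively supported tests $B_{k,l}$ with $|B_{k,l}|\le1/\xi_k$, and $\sum_kl_k/\xi_k\le1$.
\item[b)] $[B_k]\le1$, and $\rho_m(B_k)\le1/(m\xi_k)$ for $m\ge\xi_k^2$.
\item[c)] $\pr{B_k\chi}{z_k}=0$ for every $\chi\in\cE_{a_k}$.
\end{enumerate}
Then $B=\sum_kB_k$ satisfies $[B]\le400$.
\end{lemma}
\begin{proof}
Put $B^{(n)}=\sum_{\xi_k>n}B_k$, and let $m\ge1$. By a), the pieces $B_{k,l}$ of $B^{(n)}$ with $\xi_k>m^2$ can be arranged in at most $m^2+1$ consecutive groups, the sum of each group having $|\cdot|\le2/m^2$. At most $m^2$ tests $B_k$ remain. As $2m^2+1\le3^{2m}$, Lemma \ref{sum} gives
\begin{equation}\label{rho}
\rho_{10m}(B^{(n)})\le\max\Big\{\frac2{m^2},\ \max_{n<\xi_k\le m^2}\rho_m(B_k)\Big\}.
\end{equation}
We apply Lemma \ref{crit} with $R=10$. We have $|B|\le1$, and i) follows from \eqref{rho} for $B^{(0)}=B$.

To check ii), take $n$, a value $f=JB\chi$, and a special sequence $(\xi_i',J_i',z_i')$ with $\xi_1'\ge100n$ which satisfies \eqref{self}. Fewer than $n$ of the $\xi_k$ are at most $n$. Gluing as in Lemma \ref{sum}, we find $S\in\cS_{2n+1}$ such that, whenever $J_i'$ misses $S$, either $|\pr f{z_i'}|\le n^{-1/4}$, or $\pr f{z_i'}=\pr g{z_i'}$ for a value $g$ of $B^{(n)}$.

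Suppose that $\xi_i'=10m$ is none of the $\xi_k$. By the growth of the weights, $\xi_k\le m^2$ forces $\xi_k^3\le10m$, and so $\xi_k^2\le m$. Since $m\ge10n$, b), \eqref{self} and \eqref{rho} yield
$$|\pr g{z_i'}|\le10m\max\Big\{\frac2{m^2},\frac1{mn}\Big\}+\frac{10}n\le\frac{20}n.$$
If some $\xi_i'$ is one of the $\xi_k$, let $i_0$ be the last such index. The sets $\Xi(h)$ are disjoint, so the two special sequences agree before $i_0$. For $i<i_0$ we have $\pr f{z_i}=0$ if $J_i\cap J=\emptyset$, and also, by c), if $J_i\subset J$. This leaves $i_0$ and at most two more indices. Adding three points to $S$ we get a set in $\cS_{2n+4}\subset\cS_{10n}$, as required.
\end{proof}

\textbf{The set $D$.} Let $X$ be the completion of $X_0$ under
$$\|x\|=\sup\{\pr fx: f\text{ is a value of some }F\in\cW\},$$
and let $\|\cdot\|_*$ be the dual norm. If $f$ is supported in $(n-1,n]$ and $|f|\le1$, then $\chi\mapsto(\chi\circ\pi_{n-1})f$ is a test of degree $1$. It belongs to $\cW$, as one sees by taking $S=\{n\}$. Hence $\|\cdot\|$ is a norm, $\cC\subset X^*$, and
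\begin{equation}\label{tree}
\|u_\gamma\|\le1,\qquad\|u_{\gamma\cup\{n\}}-u_\gamma\|\ge1\quad(n\notin\gamma).
\end{equation}
In particular $\|f\|_\infty\le\|f\|_*$. The interval projections are contractions, so $P_nx\to x$ for every $x\in X$. Define
\begin{equation}\label{D}
D=\{x\in X:\pr fx^2\le\|f\|_*\|f\|_\infty\text{ for every }f\in\cC\}.
\end{equation}
This is a closed, convex and symmetric subset of $B_X$ which contains every $u_\gamma$.

Let $\sigma$ be the topology of pointwise convergence on $\cC$, and let $\widetilde D$ be the $\sigma$-closure of $D$ in the algebraic dual of $\cC$. It is compact and metrizable, and its points satisfy the inequality in \eqref{D}. A point $Y\in\widetilde D$ lies in $X$ exactly when $(P_nY)$ is norm Cauchy.

Let $F$ be a test of degree $d$ beyond $a$, and let $Y\in\widetilde D$. On $\cE_a$, the map $\chi\mapsto\pr{F\chi}Y$ is given by a signed measure $\alpha$ on $(\pi_a\Gamma)^d$ of variation at most $[F]$. The sum $\Lambda$ of the $d$ marginals of $|\alpha|$ is the \emph{control measure} of $(F,Y)$ at level $a$. It satisfies
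\begin{equation}\label{control}
\Lambda(\Gamma)\le d[F],\qquad|\pr{F\chi-F^G\chi}Y|\le\Lambda(G^c)\quad(\chi\in\cE_a,\ G\in\cB_a).
\end{equation}

\textbf{Weakly small moves.} From here on, $L$ is a nonempty closed convex subset of $D$. An \emph{index} is a pair $\iota=(a_\iota,\lambda_\iota)$ formed by an integer $a_\iota\ge2$ and a measure. Indices are directed by the coordinatewise order. Limits in $\iota$ are taken along a fixed ultrafilter $\cU$ containing all the tails, and families need only be defined on a member of $\cU$.

A \emph{thin net} is a family $(y_\iota,I_\iota,e_\iota,\Lambda_\iota)$ where $y_\iota\in L$, $I_\iota$ is an interval beyond $a_\iota$, the $\Lambda_\iota$ are measures of bounded mass, and the $e_\iota\ge0$ are locally constant functions with $\lim_\iota\int e_\iota\,d\lambda=0$ for every measure $\lambda$.

\begin{lemma}\label{hump}
Let finitely many thin nets and $R,\theta>0$ be given. We can select terms $(y_j,I_j,e_j,\Lambda_j)$ one after another, each from whichever net we like, so that the $I_j$ are successive and, for suitable $G_j\in\cB_{a_{\iota_j}}$:
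\begin{enumerate}
\item[a)] $\Lambda_j(G_j^c)<\theta$, and $\sum_{j\le r}1_{G_j}e_j\le\theta+\max_{j\le r}e_j$ pointwise for every $r$.
\item[b)] $|\pr f{y_i}|\le\theta$ whenever $i\ne j$, $f\in I_j\cC$, $|f|\le e_j$ and $\|f\|_*\le R$.
\end{enumerate}
The index $\iota_j$ of the $j$-th term is only required to lie in a member of $\cU$ determined by the previous choices.
\end{lemma}
\begin{proof}
Let $\Lambda^*$ be the sum of the limits of the measures of the given nets. Put $E_j=\{e_j>2^{-j}\theta\}$ and $G_j=(\bigcup_{i<j}E_i)^c$. We require $\Lambda^*(E_j)<2^{-j}\theta$. Then $G_j$ is clopen with $\Lambda^*(G_j^c)<\theta$, so we may also require $G_j\in\cB_{a_{\iota_j}}$ and $\Lambda_j(G_j^c)<\theta$. Each point belongs to at most one set $G_j\cap E_j$, which gives a).

Suppose that $f_\iota\in\cC$, $|f_\iota|\le e_\iota$ and $\|f_\iota\|_*\le R$. Then $f_\iota\to0$ weakly in $C(\Gamma)$. By Mazur's theorem, the terms indexed by any member of $\cU$ have convex combinations of arbitrarily small supremum norm. So \eqref{D} gives $\lim_\iota\pr{f_\iota}Y=0$ for every $Y\in\widetilde D$. We may therefore require $|\pr fY|\le\theta/2$ for all $f$ as in b), where $Y$ is any of the finitely many $\sigma$-limits $\lim_\iota y_\iota$. Then b) holds for $i>j$ if $y_i$ is $\sigma$-close enough to the limit of its net. It holds for $i<j$ if $a_{\iota_j}$ is large, because $y_i\in X$.
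\end{proof}

An \emph{$R$-probe} at $x\in L$ is a family $(y_\iota,H_\iota)$ with $y_\iota\in L$ and $y_\iota\to x$ in $\sigma$, where the $H_\iota$ are tests of one degree, $H_\iota$ is beyond $a_\iota$, $[H_\iota]\le R$, and $\lim_\iota\int\ov{H_\iota}\,d\lambda=0$ for every $\lambda$. The next lemma turns a probe into a move of small norm.

\begin{lemma}\label{round}
Let $(y_\iota,H_\iota)$ be an $R$-probe at $x$, and let $\xi\ge1$, an index $(a,\lambda)$ and $\eta>0$ be given. There are indices $\iota_i$, in any prescribed member of $\cU$, a $(\xi,\xi^{-2})$-average $(t_i,J_i)$ with $J_i$ beyond $\max\{a,a_{\iota_i}\}$, and a test $H$ with the following properties. Here $x'=\sum_it_iy_{\iota_i}$ and $v=\sum_it_iJ_iy_{\iota_i}$.
\begin{enumerate}
\item[a)] $\|x'-x-v\|<\eta$ and $\|v\|\le2\xi^{-1/2}$.
\item[b)] $H$ is a sum of tests with $[\,\cdot\,]\le R$, one supported in each $J_i$. Moreover $\ov H\le\eta+\max_i\ov{H_{\iota_i}}$ and $\int\ov H\,d\lambda<\eta$.
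\item[c)] $|\pr{H\chi}v-\lim_\iota\pr{H_\iota\chi}{y_\iota}|<\eta$ for every $\chi\in\cE_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $I_\iota=(a_\iota,b_\iota]$ supporting $H_\iota$ and so long that $\|y_\iota-P_{b_\iota}y_\iota\|\le1/a_\iota$. Then $\|y_\iota-x-I_\iota y_\iota\|\to0$. Together with $e_\iota=\ov{H_\iota}$ and the control measures of $(H_\iota,y_\iota)$ at level $a_\iota$, this gives a thin net. Select its terms by Lemma \ref{hump} with $\theta=\eta/2$, following the rule of Lemma \ref{avg} with $J_i=I_{\iota_i}$. We also require $a_{\iota_i}\ge a$, $\|y_{\iota_i}-x-J_iy_{\iota_i}\|<\eta$, $\int e_{\iota_i}\,d\lambda<2^{-i}\eta$, and that $\pr{H_{\iota_i}\chi}{y_{\iota_i}}$ be within $\eta/2$ of its limit for $\chi\in\cE_a$. Put $H=\sum_iH_{\iota_i}^{G_i}$.

By \eqref{control}, only the bound on $\|v\|$ remains to be proved. Let $f$ be a value of a member of $\cW$. By (A1), $\|J_if\|_\infty\le1/\xi$ except for a set of $i$ whose coefficients add up to at most $\xi^{-2}$. Hence \eqref{D} gives $|\pr fv|\le\xi^{-1/2}+\xi^{-2}$.
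\end{proof}

Taking $H_\iota=0$ and $\xi$ large, we obtain in particular that
\begin{equation}\label{closed}
\text{every closed convex subset of $L$ is relatively $\sigma$-closed in $L$.}
\end{equation}

We now define the quantity mentioned in the introduction. For $x\in L$, $j\ge3$ and a degree $d$, let $V_j^d(x)$ be the supremum of the numbers $c$ such that, for every index $(a,\lambda)$, there are $y\in L$ and a test $H$ of degree $d$ beyond $a$ with
\begin{equation}\label{V}
\|P_a(y-x)\|\le\frac1a,\quad[H]\le8^j,\quad\ov H\le1,\quad\int\ov H\,d\lambda\le1,\quad\pr{H1}y\ge c.
\end{equation}
It suffices to check this for large $a$. The function $V_j^d$ is $\sigma$-upper semicontinuous: given $(a,\lambda)$, use the index $(2a,\lambda)$ at a point $\sigma$-close to $x$. It increases with $j$, and $0\le V_j^d\le(8^j/d)^{1/2}$ by \eqref{D}. So only the $3j$ degrees $d<8^j$ matter in
$$V_j=\max\{1,\sup_dV_j^d\},$$
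and $V_j$ is also $\sigma$-upper semicontinuous.

\begin{lemma}\label{generic}
Let $\mathcal N$ be a countable family of closed convex subsets of $L$. There is $x\in L$ with $\sup_jV_j(x)<\infty$ such that every $N\in\mathcal N$ containing $x$ is a norm neighborhood of $x$ in $L$.
\end{lemma}
\begin{proof}
\textbf{Claim.} If $V_j^d(x)<c$, then every $\sigma$-neighborhood of $x$ contains a point $x'\in L$ with $\|x'-x\|\le C2^{-j}$ and $V_{j+1}^d(x')<c$.

Put $\xi=16^j$. By Lemma \ref{sum} there is an absolute integer $C_1$ such that $[H]\le C_116^j$ whenever $|H|\le2$ and $H$ is a $(\xi+1)$-admissible sum of tests with $[\,\cdot\,]\le8^{j+1}$. Let $M=160C_12^j$. Suppose that $V_{j+1}^d\ge c$ at all points of the neighborhood within distance $3M4^{-j}$ of $x$.

Fix $0<c'<c$, an index $(a,\lambda)$ with $a\ge M$ large, and a small $\eta>0$. Starting from $x_0=x$, we apply Lemma \ref{round} $M$ times. We get points $x_l\in L$ and pairs $(v_l,H_l)$ supported in successive intervals beyond $a$, with
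$$\|x_l-x_{l-1}-v_l\|<\eta,\qquad\|v_l\|\le2\cdot4^{-j},\qquad\pr{H_l1}{v_l}>c'-\eta,$$
$$\ov{H_l}\le1+\eta,\qquad\int\ov{H_l}\,d\lambda\le1,\qquad[H_l]\le C_116^j.$$
Indeed, $\|P_a(x_l-x)\|\le M\eta$ and $\|x_l-x\|\le3M4^{-j}$, so our assumption supplies the required probe at each $x_l$. Let $H=\sum_lH_l/(M(1+\eta))$. Then $\ov H\le1$, $\int\ov H\,d\lambda\le1$, and Lemma \ref{sum} with $p=1$ gives $[H]\le8^j/2+80\le8^j$. Also
$$\pr{H1}{x_M}\ge\frac{c'-\eta}{1+\eta}-8^j\big(M\eta+\|x-P_ax\|\big).$$
It follows that $V_j^d(x)\ge c$. This contradiction proves the claim.

Suppose now that $V_j(x)<c$. Apply the claim in turn to the degrees $d<8^{j+1}$, keeping the earlier strict inequalities by semicontinuity. In any $\sigma$-neighborhood of $x$ we reach a point within distance $Cj2^{-j}$ of $x$ where $V_{j+1}<c$. Repeat this inside nested $\sigma$-closed neighborhoods contained in the sets $\{V_i<c\}$, and pass to the norm limit. With $\ep_j=C\sum_{i\ge j}i2^{-i}$, we obtain:
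\begin{equation}\label{exh}
\begin{gathered}
\text{if $V_j(x)<c$, every $\sigma$-neighborhood of $x$ contains $x'\in L$}\\
\text{with $\|x'-x\|\le\ep_j$ and $\sup_iV_i(x')\le c$.}
\end{gathered}
\end{equation}

Since $V_3\le8^{3/2}<23$, the set $Z=\{x\in L:\sup_jV_j(x)<24\}$ is nonempty. For $N\in\mathcal N$, let $\partial N$ be its norm boundary relative to $L$. Let $x\in Z\cap\partial N$ and $\sup_jV_j(x)<c<24$. For each $j$ there are points of $L\setminus N$ arbitrarily close to $x$ where $V_j<c$. By \eqref{closed} and \eqref{exh}, each of them is within $\ep_j$ of $Z\setminus N$. Thus $\ov Z\setminus\partial N$ is open and dense in the norm closure $\ov Z$. So is each set $\ov Z\cap\{V_j<24\}$, and Baire's theorem finishes the proof.
\end{proof}

\textbf{Divergent martingales.} An \emph{$L$-law} is a Borel probability $\PP$ on $\widetilde D$ such that every probability $\QQ\ll\PP$ has its barycenter in $L$. Such probabilities $\QQ$, and finite convex combinations of $L$-laws, are again $L$-laws.

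Let $d$ be a degree, $\delta>0$, and $A\subset\Gamma$ clopen. We write $Y\in\Omega(d,\delta,A)$ if $Y\in\widetilde D$ and, for every $m$, there is $F_m\in\cW$ of degree $d$ beyond $m$ with
$$\ov{F_m}\le1/m\ \text{ off }A\qquad\text{and}\qquad\pr{F_m1}Y>\delta.$$
We call $(F_m)$ a \emph{witness} for $Y$. The set $\Omega(d,\delta,A)$ is a $G_\delta$. Let $\cO(d,\delta,A)$ be the convex set of barycenters of $L$-laws concentrated on it.

\begin{lemma}\label{law}
If $L$ has no extreme point, every $x\in L$ is the barycenter of an $L$-law $\PP$ with $\PP(\Omega(d,\delta,\Gamma))>0$ for some $d$ and some rational $\delta>0$.
\end{lemma}
\begin{proof}
Let $(f_i)$ be a Hamel basis of $\cC$ with $\|f_i\|_*=1$. The function $q(Y)=\sum_i2^{-i}\pr{f_i}Y^2$ is continuous and strictly convex on $\widetilde D$. For $y\in L$, let $\hat q(y)$ be the supremum of $\sum t_iq(y_i)$ over all finite convex decompositions $y=\sum t_iy_i$ in $L$. Choose an $L$-valued martingale $(x_n)$ on finite algebras $\mathcal F_n$ with $x_0=x$ and $\EE q(x_{n+1})\ge\EE\hat q(x_n)-2^{-n}$. It converges almost surely in $\sigma$ to some $Y$, whose law we call $\PP$. If $\varphi=\varphi(Y)$ is a probability density, then $\EE[\varphi Y]$ is the norm limit of the points $\EE[\EE[\varphi|\mathcal F_n]x_n]\in L$. So $\PP$ is an $L$-law with barycenter $x$.

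Suppose that $Y\in X$ almost surely. Then $Y$ is Bochner integrable and $x_n\to Y$ in norm, so $Y\in L$ almost surely. The Jankov-von Neumann selection theorem \cite[18.1]{K} gives a measurable $h(Y)\ne0$ with $Y\pm h(Y)\in L$. Let $Y'=Y\pm h(Y)$, with an independent fair sign. The conditional expectations of $Y'$ on finite algebras containing $\mathcal F_n$ take values in $L$ and approximate $Y'$. Hence
$$\EE q(Y')\le\EE\hat q(x_n)\le\EE q(x_{n+1})+2^{-n}\longrightarrow\EE q(Y),$$
contrary to strict convexity.

Thus $Y\notin X$ with positive probability. For such $Y$ there are a rational $\delta>0$ and tests $F_m\in\cW$ beyond $m$ with $\pr{F_m1}Y>\delta$. By \eqref{D} their degrees are at most $\delta^{-2}$, so $Y$ belongs to one of the countably many sets $\Omega(d,\delta,\Gamma)$.
\end{proof}

The next two lemmas show that almost every point can be detected on small sets.

\begin{lemma}\label{thin}
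Let $\PP$ be an $L$-law and $\lambda$ a measure. For each $Y$ in a Borel set $\Omega\subset\Omega(d,\delta,A)$ let a witness $(F_m^Y)$ be given. For almost every $Y\in\Omega$ there are tests $T_m$ of degree $d$ beyond $m$ such that
$$[T_m]\le C,\qquad\ov{T_m}\le2,\qquad\ov{T_m}\le2/m\ \text{ off }A,\qquad\int\ov{T_m}\,d\lambda\to0,$$
and $\liminf_m\pr{T_m\chi}Y\ge\liminf_m\pr{F_m^Y\chi}Y$ for every locally constant $\chi$.
\end{lemma}
\begin{proof}
The functions $\chi$ form a space of countable dimension. Passing to subsequences, we may assume that, for all $Y$ and $\chi$, the numbers $\pr{F_m^Y\chi}Y$ converge and $F_m^Y\chi$ converges weakly in $L_2(\lambda)$ to some $\phi_Y\chi$. The functions $\pr{F_m^Y\chi}{\,\cdot\,}$ on $\widetilde D$ are weakly null in $L_2(\PP)$. Indeed, they are bounded, and their integrals over any Borel set tend to $0$ because $\PP$ is an $L$-law.

Replace each sequence $(F_m^Y)$ by a sequence of long $1$-admissible averages of sparse, late terms. By almost orthogonality we can arrange that $F_m^Y\chi\to\phi_Y\chi$ in norm and $\sum_m\|\pr{F_m^Y\chi}{\,\cdot\,}\|_{L_2(\PP)}<\infty$ for every $\chi$. The bounds on the envelopes persist, and $[F_m^Y]\le160$ by Lemma \ref{sum}.

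With pointwise convergence, the maps $\phi_Y$ form a separable metrizable space. Choose a countable $\Omega'\subset\Omega$ giving a dense subset of it. Almost every $Y\in\Omega$ satisfies $\pr{F_m^{Y'}\chi}Y\to0$ for all $Y'\in\Omega'$ and all $\chi$. Fix such a $Y$. Given $b$, choose $Y'\in\Omega'$ with $\phi_{Y'}$ close to $\phi_Y$ on $\cE_b$. For suitable large $m,m'\ge b$, the test $\Delta_b=F_m^Y-F_{m'}^{Y'}$ is a difference of successively supported tests and
$$\int\max_{\chi\in\cE_b}|\Delta_b\chi|\,d\lambda<\frac1b,\qquad\max_{\chi\in\cE_b}|\pr{F_{m'}^{Y'}\chi}Y|<\frac1b.$$
Let $T_M=\frac1M\sum_{i=1}^M\Delta_{b_i}$, where $b_1\ge2M$ and $\Delta_{b_i}$ is supported in $(b_i,b_{i+1}]$. An interval meets at most two of these supports without containing them. Hence
$$\ov{T_M}\le\frac4M+\frac dM\sum_{i=1}^M\max_{\chi\in\cE_{b_i}}|\Delta_{b_i}\chi|,$$
and $\int\ov{T_M}\,d\lambda\to0$. Lemma \ref{sum} gives $[T_M]\le C$. The other assertions hold by construction.
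\end{proof}

\begin{lemma}\label{local}
There is an absolute rational $c_0>0$ with the following property. If $\PP$ is an $L$-law and $\lambda$ is a measure, almost every $Y\in\Omega(d,\delta,\Gamma)$ belongs to $\Omega(d,c_0\delta,A)$ for some clopen set $A$ with $\lambda(A)<1/2$.
\end{lemma}
\begin{proof}
Take $Y$ and $(T_m)$ as in Lemma \ref{thin}. Along a subsequence, $\pr{T_m1}Y>3\delta/4$ and the control measures $\Lambda_m$ of $(T_m,Y)$ at level $m$ converge to a measure $\Lambda'+\Lambda''$, with $\Lambda'\ll\lambda$ and $\Lambda''\perp\lambda$. Choose a clopen $A$ with $\lambda(A)<1/2$ and $\Lambda''(A^c)<\delta/8$.

Given $M$, the clopen sets $E_m=\{\ov{T_m}>1/M\}\setminus A$ satisfy $\Lambda'(E_m)\to0$. So we can choose $M\le m_1<\dots<m_M$ in the subsequence such that the $T_{m_i}$ are successively supported, $\sum_i\Lambda'(E_{m_i})<\delta/8$, and the sets $G_i=(\bigcup_{l<i}E_{m_l})^c$ satisfy $G_i\in\cB_{m_i}$ and $\Lambda_{m_i}(G_i^c)<\delta/4$. The test $T=\frac1M\sum_iT_{m_i}^{G_i}$ has $\ov T\le3/M$ off $A$. Also $\pr{T1}Y>\delta/2$ by \eqref{control}, and $[T]\le C$ by Lemma \ref{sum}. Dividing by an absolute constant we obtain a witness.
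\end{proof}

The following estimate will be our source of $\xi$-vectors.

\begin{lemma}\label{light}
For every $Y\in\widetilde D$ and every weight $\xi$, all large $b$ satisfy
\begin{equation}\label{eqlight}
|\pr fY|\le160(|F|+\xi^{-2})\quad\text{for all $F\in\cW$ beyond $b$ and all values $f$ of $F$.}
\end{equation}
\end{lemma}
\begin{proof}
Otherwise, passing to dominated tests, we find $F_m\in\cW$ beyond $m$ with $\pr{F_m1}Y>160(|F_m|+\xi^{-2})$. By \eqref{D} their degrees are bounded, so we may assume them equal. The tests $F_m/(|F_m|+\xi^{-2})$ have $|\cdot|\le1$ and $[\,\cdot\,]\le\xi^2$. A $1$-admissible average $T$ of $\xi^2$ of them has $[T]\le160$ by Lemma \ref{sum}, while $\pr{T1}Y>160$. This is impossible.
\end{proof}

We come to the functionals from which a small region can be deleted at bounded cost.

\begin{definition}
Fix a degree $d$. A \emph{$(K,R)$-system beyond $a$} is a quadruple $(I,\phi,e,\Lambda)$, where $I$ is an interval beyond $a$, $\phi\in I\cC$, $e\ge0$ is locally constant and $\Lambda$ is a measure of mass at most $K$, with the following property. For each $G\in\cB_a$ with $\Lambda(G^c)\le1$ there is a test $H_G$ of degree $d$ supported in $I$ such that
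$$[H_G]\le R,\qquad\ov{H_G}\le1_Ge,\qquad\|H_G1-\phi\|_*\le K.$$
\end{definition}

Note that $\|\phi\|_*\le K+R$, and that a system beyond $a$ is also a system beyond any smaller integer. We need two operations.
\begin{enumerate}
\item[i)] If $G\in\cB_a$ and $\Lambda(G^c)\le1/2$, then $(I,\phi,1_Ge,2\Lambda)$ is a $(2K,R)$-system, with the tests $H_{G\cap G'}$. We call it the \emph{restriction to $G$}. It has the same $\phi$.
\item[ii)] A $(K,R)$-system and a $(K',R)$-system beyond $a$, with successive intervals, can be added term by term, taking an interval containing both. By Lemma \ref{sum} the result is a $(K+K',240R)$-system.
\end{enumerate}
The essential point of the next lemma is that $K_0$ does not depend on $\ep$.

\begin{lemma}\label{link}
Given $d$ and $\delta$ there is $K_0$, and given also $\ep>0$ there is $R_0$, such that the following holds. For every clopen $A$, every $y\in\cO(d,\delta,A)$, every index $(a,\lambda)$ and every $\eta>0$, there are $y'\in L$ and a $(K_0,R_0)$-system beyond $a$ with
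$$\|y'-y\|\le\ep,\qquad\|P_a(y'-y)\|\le\eta,\qquad\pr\phi{y'}\ge\delta/9,$$
$$e\le1,\qquad e\le\eta\ \text{ off }A,\qquad\int e\,d\lambda\le\eta.$$
\end{lemma}
\begin{proof}
Let $\PP$ be an $L$-law on $\Omega=\Omega(d,\delta,A)$ with barycenter $y$. For $Y\in\Omega$, take a witness beyond $a$ and round up to multiples of $2^{-a}$ the masses of the atoms of its control measures at level $a$. The rounded measures have mass at most $d+1$ and belong to a fixed finite list. So there are a member $\Lambda_Y$ of the list and a witness beyond $a$ such that
\begin{equation}\label{mark}
\pr{(F_m^Y)^G1}Y>\delta-\Lambda_Y(G^c)\qquad\text{for all $m$ and all $G\in\cB_a$}.
\end{equation}
Each member of the list works on a $G_\delta$ set of points. Choosing the first one that works makes $Y\mapsto\Lambda_Y$ Borel. Put $\Lambda=\int\Lambda_Y\,d\PP$, and call a probability $\QQ\ll\PP$ \emph{good} if $\int\Lambda_Y\,d\QQ=\Lambda$. Good laws form a convex set.

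\textbf{Step 1.} We build a probe at the barycenter $x$ of a good law $\QQ$. Fix a weight $\xi$ and an index $(b,\mu)$ with $b\ge a$. Up to a $\QQ$-null set, split $\Omega$ into Borel cells $\Omega_1,\dots,\Omega_r$ of positive measure. We ask that, on each $\Omega_j$, the measure $\Lambda_Y$ be a constant $\Lambda^j$, the vector $P_bY$ vary by at most $1/b$, and the closed condition \eqref{eqlight} hold everywhere or nowhere.

Fix $j$ and an index $\iota$ with $a_\iota\ge b+r$ and $\lambda_\iota\ge r\mu$. By Lemma \ref{thin} and \eqref{mark} there is a test $T$ beyond $a_\iota$, with $[T]\le C$, $\ov T\le2$, $\ov T\le1/b$ off $A$ and $\int\ov T\,d\lambda_\iota\le1$, for which the open set
$$\{Y:\pr{T^G1}Y>\delta-\Lambda^j(G^c)-1/b\ \text{ for all }G\in\cB_a\}$$
contains a point of the support of $\QQ|_{\Omega_j}$. Condition $\QQ$ on the intersection of this set with $\Omega_j$. As $\iota$ varies, the barycenters of these conditioned laws form a thin net, together with the supports and envelopes of the tests and the corresponding control measures at level $a_\iota$.

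Select one term from each of these $r$ nets by Lemma \ref{hump}, with $\theta=1/(rb)$. Call the selected laws and tests $\QQ_j$ and $T_j$. The law $\sum_j\QQ(\Omega_j)\QQ_j$ gives each cell the same mass as $\QQ$. So it is good, and its barycenter $w$ satisfies $\|P_b(w-x)\|\le1/b$. By Lemmas \ref{sum} and \ref{hump} and \eqref{control}, the test $T=\sum_jT_j^{G_j}$ satisfies $[T]\le C$, $\ov T\le3$, $\ov T\le2/b$ off $A$, $\int\ov T\,d\mu\le1$, and
$$\pr{T^G1}w\ge\delta-\Lambda(G^c)-3/b\qquad(G\in\cB_a).$$
As $(b,\mu)$ varies, the pairs $(w,T)$ form a $C$-probe at $x$. For large $b$, Lemma \ref{light} shows that the cells where \eqref{eqlight} fails have total mass at most $\xi^{-2}$. Then
\begin{equation}\label{lightw}
|\pr fw|\le161(|F|+\xi^{-2})\quad\text{for all $F\in\cW$ beyond $b$ and all values $f$ of $F$.}
\end{equation}

\textbf{Step 2.} Apply Lemma \ref{round} to this probe, with the same $\xi$, and replace $v$ by a nearby rational vector. We call this a \emph{round of weight $\xi$}. It gives a good law with barycenter $x'$, and a pair $(v,H)$ supported in an interval as far out as we like. The quantities $\|x'-x-v\|$, $\int\ov H\,d\lambda$ and $\sup_{A^c}\ov H$ are as small as we like. The test $H$ is a $(\xi+1)$-admissible sum of tests with $[\,\cdot\,]\le C$, and
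\begin{equation}\label{oneround}
\ov H\le4,\qquad[H]\le C\xi,\qquad\pr{H^G1}v\ge\frac{3\delta}4-\Lambda(G^c)\quad(G\in\cB_a).
\end{equation}
Let $f$ be a value of $F\in\cW$, and let $S\in\cS_\xi$ attain $\rho_\xi(F)$. Apply \eqref{lightw} to $J_iF$ for the intervals $J_i$ of the average which miss $S$. The others carry total coefficient at most $\xi^{-2}$. Allowing $\xi^{-2}$ for the rational approximation, we get $|\pr fv|\le200(\rho_\xi(F)+\xi^{-2})$. Thus $\xi v/200$ is a $\xi$-vector.

\textbf{Step 3.} We now construct $y'$. Choose $N$ with $200(N^{-1/4}+2/N)\le\ep/2$. Starting from $\PP$, we perform successive rounds, each from the law produced by the previous one, following the rule of Lemma \ref{avg} for an $(N,1/N)$-average. When the rule produces $t_k$ and $b_k$, choose
$$\xi_k\in\Xi((\xi_i,J_i,z_i)_{i<k})$$
greater than $100N$ and the earlier weights, such that $l_k=t_k\xi_k$ is an integer. Perform $l_k$ rounds $(v_{k,l},H_{k,l})$ of weight $\xi_k$, in successive intervals beyond $a$, $b_k$ and $\xi_k$. Let $J_k$ be the smallest interval containing them, let $a_k=\min J_k-1$, and put
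$$z_k=\frac1{l_k}\sum_{l=1}^{l_k}\frac{\xi_kv_{k,l}}{200},\qquad F_k=\frac1{\xi_k}\sum_{l=1}^{l_k}H_{k,l}.$$
An average of $\xi_k$-vectors is a $\xi_k$-vector, so $(\xi_k,J_k,z_k)$ is special. In particular $\|z_k\|\le2$.

Let $y'$ be the barycenter of the last law. Then $y'-y$ is as close as we like to
$$u=\sum_{k,l}v_{k,l}=200\sum_kt_kz_k.$$
We have $P_au=0$, and (A2) with $n=N$ gives $\|u\|\le200(N^{-1/4}+2/N)\le\ep/2$. This yields both required bounds on $y'-y$.

\textbf{Step 4.} We construct the system. The test $\xi_kF_k$ is a $1$-admissible sum of the $H_{k,l}$, and a $(\xi_k+2)$-admissible sum of tests with $[\,\cdot\,]\le C$. By Lemma \ref{sum} and \eqref{oneround},
\begin{equation}\label{Fk}
|F_k|\le4t_k,\qquad[F_k]\le C,\qquad\rho_m(F_k)\le\frac C{m\xi_k}\quad(m\ge\xi_k^2).
\end{equation}
Let $\alpha_k$ be the signed measure on $(\pi_{a_k}\Gamma)^d$ which represents on $\cE_{a_k}$ the map
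$$\chi\mapsto200\pr{F_k\chi}{z_k}=\frac1{l_k}\sum_l\pr{H_{k,l}\chi}{v_{k,l}}.$$
Its variation is at most $C$. If $G\in\cB_a$ and $\Lambda(G^c)\le\delta/4$, then $\alpha_k(G^d)\ge\delta/2$ for every $k$, by \eqref{oneround}. For such $G$ define
$$H_G=\frac\delta8\sum_k\frac{F_k^G}{\alpha_k(G^d)},\qquad\phi=H_\Gamma1,\qquad e=\frac14\sum_k\ov{F_k}.$$
Then $\ov{H_G}\le1_Ge$, and $[H_G]\le CN=:R_0$ by Lemma \ref{sum}. The function $4e$ is bounded by a convex combination of the $\ov{H_{k,l}}$, so $e$ has the stated properties. Moreover $\pr\phi u=\delta/8$. As $\|\phi\|_*\le R_0$, we get $\pr\phi{y'}\ge\delta/9$ if the rounds start far enough out and their total error is small enough.

It remains to bound $\phi-H_G1$ independently of $N$. For $\chi$ locally constant on $\Gamma^d\times\Gamma^d$ and $s\in\Gamma^d$, put
$$\Theta_k\chi(s)=\frac{\delta}{8\alpha_k(\Gamma^d)\alpha_k(G^d)}\left(\int_{G^d}\chi(s,s')\,d\alpha_k(s')-1_{G^d}(s)\int\chi(s',s)\,d\alpha_k(s')\right).$$
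For $n\ge a$, $\Theta_k$ maps $\cE_n$ into $(C/\delta)\cE_n$. If $\chi$ vanishes off $E^{2d}$ for some set $E$, then $\Theta_k\chi$ vanishes off $E^d$. So, for any test $F$ of degree $d$ beyond $a$, $F\Theta_k$ is a test of degree $2d$ dominated by $(C/\delta)F$. By Fubini's theorem $\int\Theta_k\chi\,d\alpha_k=0$, whence
$$\pr{F_k\Theta_k\chi}{z_k}=0\qquad(\chi\in\cE_{a_k}).$$
By \eqref{oneround} and \eqref{Fk}, Lemma \ref{bal} applies to $B_k=(\delta/C)F_k\Theta_k$ for a large enough absolute constant $C$. Since $\sum_kF_k\Theta_k1=\phi-H_G1$, we obtain $\|\phi-H_G1\|_*\le C/\delta$. Therefore, if $I$ is the smallest interval containing all the $J_k$, then $(I,\phi,e,4\Lambda/\delta)$ is the required system, with $K_0=Cd/\delta$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
The closed, bounded and convex subset $D$ of the separable Banach space $X$ has KMP and fails RNP.
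\end{theorem}
\begin{proof}
For finite $\gamma$ we have $u_{\gamma\cup\{n\}}\to u_\gamma$ in $\sigma$. By \eqref{closed} with $L=D$,
\begin{equation}\label{bush}
u_\gamma\in\ov{\operatorname{co}}\{u_{\gamma\cup\{n\}}:n\notin\gamma\}.
\end{equation}
In view of \eqref{tree}, the set of all $u_\gamma$ is not dentable, so $D$ fails RNP.

Suppose that a nonempty closed convex set $L\subset D$ has no extreme point. We reach a contradiction in three steps.

\textbf{Step 1.} We choose a point. Let $\mathcal N$ consist of the norm closures of the sets
$$\sum_{\beta=0}^qp_\beta(\cO_\beta\cap U_\beta).$$
Here the $p_\beta$ are positive rationals with sum $1$, the $U_\beta$ belong to a countable base of open balls of $X$, and each $\cO_\beta$ is either $L$ or a set $\cO(d,\delta,A)$ with $\delta$ rational. This is a countable family of closed convex subsets of $L$. Let $x$ be given by Lemma \ref{generic}. By Lemma \ref{law}, $x$ is the barycenter of an $L$-law $\PP$ with $\PP(\Omega(d,\delta_0,\Gamma))=2p>0$ for some $d$ and some rational $\delta_0$. Put $\delta=c_0\delta_0$, and let $K_0$ be given by Lemma \ref{link}. All systems below have degree $d$.

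Let $\mathcal P(s,m)$ be the following statement. There is $K$ such that, for every $\ep>0$, there is $R$ such that, for every index $\iota$, there are $x_\iota\in L$ and a $(K,R)$-system $(I_\iota,\phi_\iota,e_\iota,\Lambda_\iota)$ beyond $a_\iota$ with
$$\|x_\iota-x\|\le\ep,\quad\|P_{a_\iota}(x_\iota-x)\|\le\frac1{a_\iota},\quad e_\iota\le m,\quad\int e_\iota\,d\lambda_\iota\le1,\quad\pr{\phi_\iota}{x_\iota}\ge s.$$
The zero system shows that $\mathcal P(0,1)$ holds.

\textbf{Step 2.} We show that $\mathcal P(s,m)$ implies $\mathcal P(s+p\delta/10,m')$ whenever $m'>m\ge1$.

Fix $K$ and, for each $\ep$, a family as in $\mathcal P(s,m)$. Let $\Lambda^\ep=\lim_\iota\Lambda_\iota$, and let $\Lambda^*$ be a cluster point of $\Lambda^\ep$ as $\ep\to0$. By Lemma \ref{local}, there are clopen sets $A_1,\dots,A_q$ with $\Lambda^*(A_\beta)<1/2$ and disjoint Borel sets $\Omega_\beta\subset\Omega(d,\delta,A_\beta)$ of positive probability with $\sum_\beta\PP(\Omega_\beta)>p$. Choose rationals $0<p_\beta<\PP(\Omega_\beta)$ with $\sum_{\beta\ge1}p_\beta\ge p$. Conditioning $\PP$ on the $\Omega_\beta$ and collecting the remainder, we write
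$$x=\sum_{\beta=0}^qp_\beta x^\beta,\qquad x^0\in\cO_0:=L,\qquad x^\beta\in\cO_\beta:=\cO(d,\delta,A_\beta)\quad(\beta\ge1).$$
Put $K_1=2K+K_0$. The new constant will be $K'=2(q+1)K_1$.

Let $\ep>0$ be small, and take basic balls $U_\beta\ni x^\beta$ of diameter at most $\ep$. The corresponding member $N$ of $\mathcal N$ contains $x$, so it is a neighborhood of $x$ in $L$. Choose $\ep'>0$ such that $N$ contains all points of $L$ within $\ep'$ of $x$, and $\Lambda^{\ep'}(A_\beta)<1/2$ for all $\beta\ge1$. We use the family associated with $\ep'$. As $x_\iota\in N$, there are $y_\iota^\beta\in\cO_\beta\cap U_\beta$ with
$$\Big\|x_\iota-\sum_\beta p_\beta y_\iota^\beta\Big\|\le\frac1{a_\iota}.$$

Let $\beta\ge1$. For $\iota$ in a member of $\cU$ we have $A_\beta\in\cB_{a_\iota}$ and $\Lambda_\iota(A_\beta)<1/2$, so the system of index $\iota$ can be restricted to $A_\beta^c$. Apply Lemma \ref{link} to $y_\iota^\beta$, with $\ep$, the index $(\max I_\iota,\lambda_\iota)$ and $\eta=1/a_\iota$. Call the resulting point $w_\iota^\beta$, and add the resulting system to the restricted one. For $\beta=0$, put $w_\iota^0=y_\iota^0$ and keep the original system. For every $\beta$ we now have a $(K_1,R_1)$-system $(I_\iota^\beta,\phi_\iota^\beta,e_\iota^\beta,\Lambda_\iota^\beta)$ beyond $a_\iota$, with $R_1$ independent of $\iota$.

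For $\beta\ge1$, the function $e$ of the restricted system vanishes on $A_\beta$, while that of the new system is at most $1$ on $A_\beta$ and at most $1/a_\iota$ elsewhere. Hence, for all $\beta$,
\begin{equation}\label{key}
e_\iota^\beta\le m+\frac1{a_\iota},\qquad\int e_\iota^\beta\,d\lambda_\iota\le2,\qquad\|w_\iota^\beta-x^\beta\|\le2\ep.
\end{equation}
Let $Y^\beta$ be the $\sigma$-limit of $w_\iota^\beta$, and let $s^\beta=\lim_\iota\pr{\phi_\iota^\beta}{w_\iota^\beta}$. The $\phi_\iota$ are bounded in $X^*$, and $\|P_{\max I_\iota}(w_\iota^\beta-y_\iota^\beta)\|\to0$. Therefore
\begin{equation}\label{gain}
\sum_\beta p_\beta Y^\beta=x,\qquad\sum_\beta p_\beta s^\beta\ge\lim_\iota\pr{\phi_\iota}{x_\iota}+\frac\delta9\sum_{\beta\ge1}p_\beta\ge s+\frac{p\delta}9.
\end{equation}

Now fix an index $(a,\lambda)$ and a small $\theta\in(0,1/2)$. The families $(w_\iota^\beta,I_\iota^\beta,e_\iota^\beta,\Lambda_\iota^\beta)$ are $q+1$ thin nets. Select one term from each by Lemma \ref{hump}, with $R_1$ and $\theta$, and drop the subscript $\iota$ for the selected terms. We may take the indices with $a_\iota\ge\max\{a,1/\theta\}$, and such that
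$$\|P_a(w^\beta-Y^\beta)\|\le\frac1a,\quad\int e^\beta d\lambda\le\frac1{q+1},\quad\pr{\phi^\beta}{w^\beta}\ge s^\beta-\theta,\quad\max_{\beta'}\|I^\beta x^{\beta'}\|\le\ep.$$
Restrict each selected system to the set given for it by Lemma \ref{hump}, and add the results. We obtain a $(K',R')$-system beyond $a$, where $R'$ depends only on $R_1$ and $q$. It has $\phi=\sum_\beta\phi^\beta$, $e\le m+2\theta$ and $\int e\,d\lambda\le1$. By \eqref{key} and \eqref{gain}, the point $x'=\sum_\beta p_\beta w^\beta\in L$ satisfies $\|x'-x\|\le2\ep$ and $\|P_a(x'-x)\|\le1/a$.

To estimate the cross terms, let $\beta\ne\beta'$ and let $H_\Gamma$ be the test of the $\beta$-th selected system for $G=\Gamma$. By Lemma \ref{hump} b) and \eqref{key},
$$|\pr{\phi^\beta}{w^{\beta'}}|\le|\pr{H_\Gamma1}{w^{\beta'}}|+K_1\|I^\beta w^{\beta'}\|\le\theta+3K_1\ep.$$
Consequently
$$\pr\phi{x'}\ge s+\frac{p\delta}9-\theta-q(\theta+3K_1\ep).$$
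The numbers $q$ and $K_1$ were fixed before $\ep$ and $\theta$. So, for all small $\ep$ and $\theta$, the right side is at least $s+p\delta/10$ and $m+2\theta\le m'$. This completes Step 2.

\textbf{Step 3.} By iteration, $\mathcal P(s,2)$ holds for every $s$. Use it with $\ep$ so small that $K\ep\le1/2$. For large $a_\iota$, the test $H_\Gamma$ of the system of index $\iota$ satisfies
$$\pr{H_\Gamma1}{x_\iota}\ge s-K\|I_\iota x_\iota\|\ge s-1.$$
If $8^j\ge R$, the point $x_\iota$ and the test $H_\Gamma/2$ satisfy \eqref{V} with $c=(s-1)/2$. Thus $\sup_jV_j(x)=\infty$, contrary to the choice of $x$.
\end{proof}

\section{A Banach space with separable dual which has KMP and fails RNP}

The set $D$ is large enough to absorb the unit ball of an interpolation space. We use the following result of Davis, Figiel, Johnson and Pe\l czy\'nski \cite[Lemma 1]{DFJP}.

\begin{lemma}\label{dfjp}
Let $W$ be a bounded, convex and symmetric subset of a Banach space $X$, and let $\|\cdot\|_m$ be the gauge of $2^mW+2^{-m}B_X$. Let $\XX$ be the set of those $x\in X$ for which $\|x\|_{\XX}=(\sum_{m\ge1}\|x\|_m^2)^{1/2}$ is finite. Then $\XX$ is a Banach space, $W\subset B_{\XX}$, and the inclusion $j:\XX\to X$ is bounded. Moreover, $j^{**}$ is injective and $(j^{**})^{-1}(X)=\XX$.
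\end{lemma}

\begin{theorem}\label{space}
There is a real Banach space $\XX$ with separable dual which has KMP and fails RNP.
\end{theorem}
\begin{proof}
Apply Lemma \ref{dfjp} to our space $X$ and to the convex hull $W$ of the vectors $\pm u_\gamma$. Let $x\in B_{\XX}$ and $f\in\cC$ with $\|f\|_*=1$. Choose $m\ge1$ with $2^{m-1}\le\|f\|_\infty^{-1/2}<2^m$. Since $\|x\|_m\le1$,
$$|\pr fx|\le2^m\|f\|_\infty+2^{-m}\le3\|f\|_\infty^{1/2}.$$
Hence $B_{\XX}\subset3D$.

Let $M$ be a nonempty closed, bounded and convex subset of $\XX$, and let $\ov M^{w^*}$ be its weak-star closure in $\XX^{**}$. By Lemma \ref{dfjp},
$$j^{**}\big(\ov M^{w^*}\big)\cap X=j\big(\ov M^{w^*}\cap\XX\big)=j(M).$$
As $j^{**}(\ov M^{w^*})$ is weak-star compact, $j(M)$ is closed in $X$. It lies in a multiple of $D$, so it has an extreme point by Theorem \ref{main}. Since $j$ is injective, so does $M$. Thus $\XX$ has KMP.

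In particular, the closed convex hull in $\XX$ of $\{u_{\gamma\cup\{n\}}:n\notin\gamma\}$ is closed in $X$, so it contains $u_\gamma$ by \eqref{bush}. By \eqref{tree}, each of the vectors $u_{\gamma\cup\{n\}}$ is at distance at least $1/\|j\|$ from $u_\gamma$ in $\XX$. So the $u_\gamma$ form a non-dentable subset of $B_{\XX}$, and $\XX$ fails RNP.

Finally, \eqref{closed} applied to intersections of $D$ with closed half-spaces shows that $\sigma$ agrees on $D$ with the weak topology of $X$. Since $j^{**}$ is injective, the weak topologies of $\XX$ and $X$ agree on $B_{\XX}$. Hence $B_{\XX}$ is weakly metrizable, which means that $\XX^*$ is separable.
\end{proof}

Combining this with the positive results quoted in the introduction, we get the following.

\begin{corollary}
The space $\XX$ has these further properties.
\begin{enumerate}
\item[i)] A closed, bounded and convex subset of $\XX$ is SR if and only if it has RNP. In particular, $B_{\XX}$ has KMP and fails both SR and CPCP.
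\item[ii)] For every locally convex topology $\tau$ on $B_{\XX}$ containing the weak topology, in the sense of \cite{LM}, $B_{\XX}$ is $\tau$-SR if and only if it has $\tau$-CPCP.
\item[iii)] $\ell_2(\XX)$ fails KMP.
\end{enumerate}
\end{corollary}
\begin{proof}
A strongly regular set with KMP has RNP \cite{S2}, which gives i). In a separable space, a $\tau$-SR set with KMP has $\tau$-CPCP \cite[Theorem 2.6]{LM}, which gives ii). The space $\ell_2(\XX)$ fails RNP and is isomorphic to its square, so it fails KMP by \cite{S1}.
\end{proof}

By i), the main theorem of \cite{LM} becomes false if strong regularity is omitted, even for the weak topology on the unit ball of a space with separable dual.

\end{document}
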